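# Finite statistics of conformal and field-carried charges in three or more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Doplicher–Haag–Roberts (DHR) classification allows irreducible superselection sectors with infinite statistics. Such sectors exist in low dimensions. In higher dimensions they have been excluded for massive particles, using an isolated mass shell. We prove that in spacetime dimension d ≥ 3 every irreducible, conformally covariant DHR sector of positive energy has finite statistics. For Poincaré covariant theories we prove the same for every sector carried by a local field with the Bisognano–Wichmann analyticity property. We use no particle structure, mass gap, split property or stress tensor.

## 1. Introduction

An irreducible DHR sector in d ≥ 3 has a statistics parameter λ ∈ {0} ∪ {±1/n : n ≥ 1} [DHR1]. The case λ = 0 is called infinite statistics. A covariant sector has an antiparticle sector exactly when λ ≠ 0 [DHR2]. Whether λ = 0 can occur has been open since 1971.

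**Previous results.**

* Fredenhagen [F1] proved that λ ≠ 0 if the sector has an isolated massive one-particle shell. Buchholz and Fredenhagen [BF] extended this to all massive one-particle representations. This is the state of the question recorded in Doplicher's survey [D], and I know of no later general theorem.
* On the circle, irreducible conformal sectors with infinite statistics exist [F2, Ca].
* Guido and Longo [GL1] constructed a weak conjugate ρ̄ of a covariant sector ρ, whatever its statistics. Bertozzini, Conti and Longo [BCL] studied the associated weights. These works do not show that ρ̄ρ contains the vacuum.
* In the classification of subsystems in four dimensions, the absence of infinite statistics is taken as a hypothesis [CDR, CC].

**What is new.** Theorem A settles the question for conformal sectors in all dimensions d ≥ 3. Such sectors never have an isolated massive shell. Theorem B and Corollary C settle it for Poincaré covariant charges carried by local fields, with massless excitations allowed. These results also exclude continuous decompositions into sectors. Theorem D gives a mass-gap criterion that needs no one-particle states.

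I do not settle the case of an arbitrary Poincaré covariant sector with neither a regular field nor a gap. Non-covariant sectors are not treated.

**Method.** Following Ruzzi [R], who seeks conjugates by extending a sector to the presheaf of commutants, we allow matrix-valued morphisms. He assumes finite statistics; here we prove it.

We extend ρ to the commutants of wedge algebras and let the wedge recede in a lightlike direction. Using the morphism ρ ⊕ id ⊕ id ⊕ ⋯, we take square roots of the resulting states. These are unit vectors in the representation ρ̄ρ. One null momentum stays bounded on them, while the modular generator of a parabolic cut of the null plane tends to zero. For d ≥ 3 this contradicts the uncertainty relation in a transverse direction, unless ρ̄ρ contains the vacuum.

Three other ideas are borrowed: modular generators of null cuts [CTT], minimizing null energy over purifications [Wa, CF], and the Beurling–Deny inequality in a standard form [Ci].

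## 2. Assumptions and results

### Geometry

Let d ≥ 3, and put u = x¹ + x⁰, v = x¹ − x⁰, y = x². Any remaining coordinates are suppressed. Let W = {u > 0, v > 0}, so that W′ = {u < 0, v < 0}. Put

$$j(u,v,y)=(-u,-v,y),\qquad \Lambda_t(u,v,y)=(e^{-2\pi t}u,\ e^{2\pi t}v,\ y).$$

Let τ_c be translation by c in y. For an affine function f(y) = a + 2ry, define the Poincaré transformation

$$g_f(u,v,y)=(u+f(y)-r^2v,\ v,\ y-rv).$$

Then

$$g_fg_{f'}=g_{f+f'},\quad jg_fj=g_{-f},\quad \Lambda_tg_f\Lambda_t^{-1}=g_{e^{-2\pi t}f},\quad \tau_cg_f\tau_c^{-1}=g_{f(\cdot-c)}.\tag{1}$$

The translations and the g_f generate a simply connected group G. We regard G and the Λ_t as lying in the universal cover of the Poincaré group.

In any unitary representation, write the translations in u, v and y as $e^{isP_+}$, $e^{-isP_-}$ and $e^{-isP_y}$. Write g_f as $e^{i(aP_++2rY)}$. Then P₊ commutes with Y and P_y, and

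$$e^{-icP_y}\,Y\,e^{icP_y}=Y-cP_+ .\tag{2}$$

The spectrum condition gives P_± ≥ 0 and P_y² ≤ 4P₊P₋. Commutation of self-adjoint operators always means strong commutation. Sums of commuting operators are defined by joint functional calculus.

### The net

Let O ↦ 𝒜(O) be a net of von Neumann algebras over double cones, acting on a separable Hilbert space H ≠ ℂ. For an open set S, let 𝔄(S) be the C\*-algebra generated by the 𝒜(O) with Ō ⊂ S. Put 𝔄 = 𝔄(ℝᵈ). We make the following standard assumptions.

1. The net is covariant under a positive-energy representation U of the Poincaré group, with a unique, cyclic vacuum Ω. We write α_g = Ad U(g) and ω = ⟨Ω, ·Ω⟩.
2. *Additivity:* 𝒜(O) ⊂ ⋁𝒜(O_i) whenever the O_i cover O.
3. *Haag duality:* 𝒜(O) = 𝔄(O′)′.
4. *The Bisognano–Wichmann property:* the modular objects of M = 𝔄(W)″ and Ω satisfy Δ^{it} = U(Λ_t), J𝒜(O)J = 𝒜(jO) and JU(g)J = U(jgj).

Assumption 4 holds for nets generated by Wightman fields [BW] and is automatic for conformal nets [BGL]. It implies M = 𝔄(W′)′.

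We use the usual consequences [H]: irreducibility, the Reeh–Schlieder property, weak clustering, and Borchers' property B. The last says that a nonzero projection in 𝒜(O) is the range of an isometry in 𝒜(O₁) whenever Ō ⊂ O₁.

### Sectors

A DHR representation is unitarily equivalent to a transportable endomorphism ρ of 𝔄 that acts trivially on 𝔄(O₀′). We always take Ō₀ ⊂ W.

Call ρ **admissible** if it is covariant under a positive-energy representation U_ρ of the universal cover of the Poincaré group, with U_ρ(g) ∈ ρ(𝔄)″. The last condition is automatic for irreducible ρ. Subrepresentations of admissible representations are admissible. Put

$$\Delta_\rho^{it}=U_\rho(\Lambda_t),\qquad z(g)=U_\rho(g)U(g)^*,\qquad b^g=U_\rho(g)\,b\,U(g)^*\quad(b\in B(H)).$$

By Haag duality, z(g) is localized in any double cone containing O₀ ∪ gO₀. The weak conjugate and the product representation are

$$\bar\rho=\mathrm{Ad}J\circ\rho\circ\mathrm{Ad}J,\qquad \bar U(g)=JU_\rho(jgj)J,$$

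$$\sigma=\bar\rho\rho,\qquad U_\sigma(g)=\bar\rho(z(g))\,\bar U(g).$$

Call ρ **conformal** if U and U_ρ extend to unitary representations of the universal cover of SO₀(d,2) that are locally covariant. This means that whenever g is the endpoint of a path from the identity that keeps Ō in Minkowski space,

$$\alpha_g(\mathcal A(O))=\mathcal A(gO),\qquad U_\rho(g)\rho(a)U_\rho(g)^*=\rho(\alpha_g(a))\quad (a\in\mathcal A(O)).$$

A **field** for ρ localized in O is a bounded operator A, from H to the space of ρ, with ρ(n)A = An for all n ∈ 𝔄(O′). Call A **regular** if there is a vector ζ such that

$$U_\rho(g)A\Omega\in\mathrm{Dom}\,\Delta_\rho^{1/2},\qquad \Delta_\rho^{1/2}U_\rho(g)A\Omega=U_\rho(jgj)\zeta\tag{3}$$

for every g ∈ G with gŌ ⊂ W. This is the usual Bisognano–Wichmann relation for a charge-carrying field.

**Theorem A.** *Every admissible conformal DHR representation is a direct sum of irreducible representations with finite statistics. In particular, every irreducible conformal DHR sector of positive energy has finite statistics.*

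**Theorem B.** *An admissible representation with a nonzero regular field contains an irreducible subrepresentation with finite statistics. If the ranges of its regular fields span a dense subspace, it is a direct sum of such subrepresentations.*

**Corollary C.** *Let O ↦ ℱ(O) be a field net on a separable space H_F ⊃ H, covariant under a positive-energy representation U_F extending U. Let π be a U_F-covariant representation of 𝔄 on H_F that restricts to the vacuum representation on H. Assume:*

* *π(𝒜(O)) ⊂ ℱ(O) ⊂ π(𝔄(O′))′, and Ω is cyclic for each ℱ(O);*
* *Ω is separating for ℱ(W), with Δ_F^{it} = U_F(Λ_t) and J_F U_F(g) J_F = U_F(jgj);*
* *U_F(g) ∈ π(𝔄)″ for all g.*

*Then π is a direct sum of DHR sectors with finite statistics.*

The second hypothesis is the Bisognano–Wichmann property of a Bose–Fermi field net [GL2]. No gauge group is assumed.

**Theorem D.** *Let ρ be irreducible and admissible. If the energy spectrum of U_σ lies in {0} ∪ [m, ∞) for some m > 0, then ρ has finite statistics.*

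Theorems A and B both follow from one criterion. Let 𝓔 be the set of b ∈ M such that, for every affine f ≤ y²,

$$b^{g_f^{-1}}\in M,\qquad U_\rho(g_f)^*b\Omega\in\mathrm{Dom}\,\Delta_\rho^{1/2},\qquad \Delta_\rho^{1/2}U_\rho(g_f)^*b\Omega=U_\rho(g_f)\Delta_\rho^{1/2}b\Omega .\tag{4}$$

**Proposition 1.** *Let ρ be admissible and suppose that*

> **(V)** *both 𝓔Ω and Δ_ρ^{1/2}𝓔Ω are total in H.*

*Then ρ contains an irreducible subrepresentation with finite statistics.*

The region behind this condition is

$$V=\{0<v<1,\ u>y^2/(1-v)\}.$$

It satisfies g_f⁻¹V ⊂ W for every affine f ≤ y². Indeed, a + 2ry ≤ y² means a ≤ −r², and then on V

$$u-a-2ry-r^2v\ \ge\ u-y^2/(1-v)>0.$$

## 3. Standard tools

**(T1) Positivity and boosts** [BCL, Prop. 2.4]. Let D be positive and injective, and let C be self-adjoint with $D^{it}CD^{-it}=e^{-2\pi t}C$. Then C ≥ 0 if and only if

$$D^{1/2}e^{iaC}\supset e^{-iaC}D^{1/2}\quad\text{for all }a>0.$$

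In that case the same analytic continuation gives $D^{1/4}e^{iaC}\zeta=e^{-aC}D^{1/4}\zeta$ for ζ ∈ Dom D^{1/2}. If the scaling factor is $e^{2\pi t}$, the statements hold with $e^{iaC}$ and $e^{-iaC}$ interchanged, by complex conjugation.

**(T2) Natural cones** [T, Chapters VI–IX]. Consider a left Hilbert algebra with Tomita operator S = JΔ^{1/2} and left von Neumann algebra N.

* The closure 𝒫 of the set of vectors Δ^{1/4}(ζζ^♯) is a self-dual cone. It is fixed pointwise by J and preserved by Δ^{it} and by aJaJ for a ∈ N.
* An involutive subalgebra that is a core for S gives the same cone and the same left bounded vectors.
* Every positive normal functional has a unique representing vector in 𝒫, and ‖ξ − ξ′‖² ≤ ‖ω_ξ − ω_{ξ′}‖ for ξ, ξ′ ∈ 𝒫.
* Every vector has a polar decomposition η = w|η|. Here |η| ∈ 𝒫, and w ∈ N is a partial isometry from the support of |η| to that of η.

**(T3) Half-sided modular inclusions** [Wi, AZ; for real subspaces, L]. Let 𝖧₁ ⊂ 𝖧 be standard real subspaces, and let Δ, J belong to 𝖧. Suppose Δ^{−it}𝖧₁ ⊂ 𝖧₁ for t ≥ 0. Then 𝖧₁ = e^{iK}𝖧 for some K ≥ 0 with $\Delta^{it}K\Delta^{-it}=e^{-2\pi t}K$ and JKJ = K.

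**(T4) The Borchers–Arveson theorem** [P, §8.4]. Suppose C ≥ 0 and e^{itC} normalizes a von Neumann algebra N. There is a unique C_N ≥ 0 affiliated with N such that

* e^{itC_N} induces the same automorphisms of N, and
* 1(C_N ≤ δ) has central support 1 for every δ > 0.

This *minimal generator* depends only on the automorphism group. It commutes with C, and C − C_N is positive and affiliated with N′.

## 4. The tail at null infinity

From now on ρ is admissible. Being transportable, ρ extends normally to the commutant of every wedge algebra. Put

$$M_s=\rho(\mathfrak A(W'+s\partial_u))'=e^{isP_+}Me^{-isP_+},$$

$$\mathcal R=\rho(\mathfrak A(\{v<0\}))'',\qquad \mathcal T=\mathcal R'=\bigcap_s M_s .$$

In this section all generators are those of U_ρ. The algebras M_s decrease with s. The algebra 𝒯 is normalized by U_ρ(g_f), U_ρ(τ_c) and U_ρ(Λ_t). We do not claim that 𝒯 is trivial, even for irreducible ρ.

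**Lemma 2.**

(a) *P₊ is affiliated with ℛ. Hence 𝒯 consists exactly of the elements of M that commute with P₊.*

(b) *The boosts fix the centre of 𝒯 pointwise.*

*Proof.* (a) Fix c > 0. Let a be local, and let h be a Schwartz function whose transform ĥ(k) = ∫h(s)e^{iks}ds is supported in (−∞, −c). Put

$$a(h)=\int h(s)\,e^{isP_+}\rho(a)e^{-isP_+}\,ds .$$

Let N be the joint kernel of all such a(h) with a localized in {v < 0}. Its projection lies in ℛ and commutes with P₊. Also N ⊃ 1(P₊ ≤ c)H. It suffices to prove equality.

Let ζ ∈ N, and let a be any local observable. Translating a in v gives $a(h)e^{itP_-}\zeta=0$ for t in a half-line. Since P₋ ≥ 0, this holds for all t. So a(h)ζ = 0.

If equality fails, choose 0 ≠ ζ ∈ N with P₊-spectrum in a compact subset of [c + 2δ, ∞), for some δ > 0. Let ζ′ ∈ 1(P₊ ≤ δ)H. Choose ĥ equal to 1 on the relevant spectral differences. Then

$$\langle\zeta',\rho(a)\zeta\rangle=\langle\zeta',a(h)\zeta\rangle=0 .$$

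So the projection onto the closure of ρ(𝔄)ζ is orthogonal to 1(P₊ ≤ δ). By admissibility it commutes with the boosts, which rescale P₊. It is therefore zero, a contradiction.

(b) The algebras 𝒯_c = ρ(𝔄({v < c}))′ are totally ordered by inclusion, so their centres commute with one another. The abelian algebra generated by these centres is normalized by $e^{isP_-}$. By (T4) it is fixed pointwise. Hence the centre of 𝒯 lies in ⋂𝒯_c = ρ(𝔄)′, which commutes with U_ρ. ∎

## 5. A standard form containing both ρ and σ

Let I = {0, 1, 2, …}. Put (ρ₀, U₀) = (ρ, U_ρ), and (ρ_i, U_i) = (id, U) for i ≥ 1. Define z_i, Δ_i, ρ̄_i and Ū_i as in Section 2.

Let ℳ = M ⊗̄ B(ℓ²(I)), with matrix units e_{ik}, and put e = e₀₀. It acts standardly, by matrix multiplication, on ℋ = ℓ²(I × I; H). The conjugation is $(\mathbf J\zeta)_{ik}=J\zeta_{ki}$. Let 𝒫 be the natural cone.

Define a representation **U** of the covering group by letting **U**(g) act on the entry (i,k) as $\bar\rho_k(z_i(g))\bar U_k(g)$. The commuting projections e and **J**e**J** split ℋ into four blocks. We name two of them:

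* ℋ_σ is the entry (0,0), and carries U_σ.
* ℋ_ρ = H ⊗ ℓ² consists of the entries (0,k) with k ≥ 1, and carries U_ρ ⊗ 1.

For g near the identity, z(g) is localized in W, where ρ̄ acts trivially. With **z**(g) = diag(z_i(g)) ∈ ℳ we then have

$$\mathbf U(g)=\mathbf J\,\mathbf z(jgj)\,\mathbf J\ \mathbf z(g)\,U(g).\tag{5}$$

Hence **U** is continuous. Also **JU**(g)**J** = **U**(jgj), first near the identity and then for all g.

For a bounded operator matrix a, put $\beta_g(a)_{ik}=U_i(g)a_{ik}U_k(g)^*$. The first factor **Jz**(jgj)**J** in (5) commutes with ℳ. Subdividing a path therefore gives the following rule.

> **(R)** If g_t is a path starting at the identity and $\beta_{g_t}(a)\in\mathcal M$ for all t, then $\mathbf U(g_t)a\mathbf U(g_t)^*=\beta_{g_t}(a)$.

The rule applies to every a ∈ ℳ for translations by x ∈ W̄. It also applies to a ∈ 𝒯e for g_f, τ_c and Λ_t.

The unitaries z(Λ_t) form a cocycle in M for the modular group of ω. By Connes' theorem there is a normal faithful semifinite weight ψ on M with (Dψ : Dω)_t = z(Λ_t), as in [BCL]. Let Ψ = ψ ⊕ ω ⊕ ω ⊕ ⋯ on ℳ. By (5), its modular group on ℋ is

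$$\mathbf\Delta^{it}=\mathbf U(\Lambda_t).$$

Let 𝔫 = {a : Ψ(a\*a) < ∞}, let a ↦ â ∈ ℋ be the GNS map, and put **S** = **JΔ**^{1/2}.

For b ∈ M and k ≥ 1, the element be_{ik} lies in 𝔫, and its GNS vector is bΩ in the entry (i,k). Its adjoint lies in 𝔫 exactly when bΩ ∈ Dom Δ_i^{1/2}. For i = 0 these b form a weakly dense right ideal, and the vectors bΩ form a core for Δ_ρ^{1/2}. Writing b† = JΔ_ρ^{1/2}bΩ, we have

$$(bn)^\dagger=n^*b^\dagger\qquad(n\in M).\tag{6}$$

Call an operator C ≥ 0 on ℋ a **Markov generator** if

* it commutes with e, **J** and P₊;
* its restriction to ℋ_ρ has the form C_ρ ⊗ 1;
* $e^{-tC}\mathcal P\subset\mathcal P$ for all t ≥ 0.

**Lemma 3.** *The representation **U** satisfies the spectrum condition, and P₊ and P₋ are Markov generators. Moreover, β_{τ_c} preserves 𝔫, and the GNS vector of β_{τ_c}(a) is **U**(τ_c)â.*

*Proof.* Let 𝔠 be the span of the be_{i1} with bΩ ∈ Dom Δ_i^{1/2}. Let 𝔞₀ be the span of 𝔠𝔠\*. This is a \*-algebra. Its GNS vectors are dense and invariant under **Δ**^{it}, so they form a core for **S**.

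Let x ∈ W̄. Each U_i has positive energy, so (T1) gives

$$\Delta_i^{1/2}U_i(x)\supset U_i(jx)\Delta_i^{1/2}.$$

Thus β_x𝔠 ⊂ 𝔠, and

$$\widehat{\beta_x(a)}=\mathbf U(x)\hat a\tag{7}$$

holds for a ∈ 𝔠 and for a ∈ 𝔠\*. By (R) it holds for their products, hence on 𝔞₀.

It follows that **SU**(x) ⊃ **U**(x)**S**. By (T1), P₊ ≥ 0 on ℋ. Lorentz covariance then gives the spectrum condition.

For x = (u,v,0) with u, v ≥ 0 and a ∈ 𝔞₀, (T1) and (7) give

$$e^{-uP_+-vP_-}\,\mathbf\Delta^{1/4}\,\widehat{aa^*}=\mathbf\Delta^{1/4}\,\widehat{\beta_x(a)\beta_x(a)^*}\in\mathcal P .$$

By (T2), P₊ and P₋ are Markov generators.

Finally, the translation vectors of both τ_c and τ_{−c} lie in W̄. So **U**(τ_c) is an automorphism of the left Hilbert algebra of 𝔞₀. Hence (7) extends to all left bounded vectors, that is, to 𝔫. ∎

## 6. The generator of the parabolic cut

In this section we assume (V).

**Lemma 4.** *There is a Markov generator K with the following properties.*

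(a) $\mathbf\Delta^{it}K\mathbf\Delta^{-it}=e^{-2\pi t}K$.

(b) *K commutes with Y, and* $K_c:=\mathbf U(\tau_c)K\mathbf U(\tau_c)^*=K-2cY+c^2P_+$.

(c) *e^{itK} normalizes 𝒯e for all real t.*

*Proof.* Let F be a quadratic polynomial in y with positive leading coefficient. Write a_f = **U**(g_f)\* a **U**(g_f). Define

$$\mathcal M_F=\{a:\ a_f\in\mathcal M\text{ for all affine }f\le F\}.$$

Let 𝔫_F be the set of a ∈ ℳ_F such that all these a_f lie in 𝔫 and the vector $\mathbf U(g_f)\widehat{a_f}$ is independent of f. This is a left ideal of ℳ_F. Let 𝖧_F be the closure of the set of these vectors for self-adjoint a ∈ 𝔫_F.

The spaces 𝖧_F decrease as F increases. By (1) and Lemma 3,

$$\mathbf U(g_f)\mathsf H_F=\mathsf H_{F+f},\qquad \mathbf\Delta^{it}\mathsf H_F=\mathsf H_{e^{-2\pi t}F},\qquad \mathbf U(\tau_c)\mathsf H_F=\mathsf H_{F(\cdot-c)}.\tag{8}$$

*Step 1: construction of K.* Take F = y². Then f = 0 is allowed, so ℳ_F ⊂ ℳ and 𝖧_F ⊂ 𝖧 := ker(**S** − 1). Put 𝔟 = 𝔫_F ∩ 𝔫_F\*.

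By (4) and (R), applied to the path $g_{-tf}$ with 0 ≤ t ≤ 1, the algebra 𝔟 contains be_{0k} for all b ∈ 𝓔 and k ≥ 1. It also contains ne_{kl} for all n ∈ 𝔄(V) and k, l ≥ 1. Together with their adjoints, these elements give dense sets of GNS vectors in three of the four blocks, by (V) and the Reeh–Schlieder property. The products (be₀₁)(b₁e₀₁)\* give the vectors bb₁†, which are total in ℋ_σ by (V).

So the GNS vectors of 𝔟 are dense. They form a left Hilbert algebra whose standard real subspace is $\mathsf H_{y^2}$. Its left von Neumann algebra is all of $\mathcal M_{y^2}$, because 𝔫_F is a left ideal and 𝔟 acts nondegenerately.

By (8) and (T3), there is K ≥ 0 satisfying (a), commuting with **J**, and such that

$$\mathsf H_{ty^2}=e^{itK}\mathsf H\qquad(t>0).$$

Let w be a scalar unitary matrix commuting with e. It commutes with **U** and lies in the centralizer of Ψ. So w**J**w**J** preserves both 𝖧 and $\mathsf H_{y^2}$. It therefore commutes with both modular groups, and hence with K. The four blocks are the isotypic components for this group of unitaries. Thus K preserves the blocks and has the form K_ρ ⊗ 1 on ℋ_ρ.

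*Step 2: the cone.* Let 𝒫₁ be the natural cone of 𝔟. Its modular operator is **Δ**₁ = e^{iK}**Δ**e^{−iK}. By (T1), the operator T = e^{−K}e^{−iK} maps $\mathbf\Delta_1^{1/4}\hat a$ to $\mathbf\Delta^{1/4}\hat a$ for a ∈ 𝔟. Hence T𝒫₁ ⊂ 𝒫.

Self-duality gives T\*𝒫 ⊂ 𝒫₁. So e^{−2K} = TT\* preserves 𝒫. By (a), so does e^{−tK} for every t > 0.

*Step 3: commutation.* Put Z = c²P₊ − 2cY. By (8),

$$e^{itK_c}\mathsf H=\mathsf H_{t(y-c)^2}=e^{itZ}e^{itK}\mathsf H\qquad(t>0).$$

Equate the modular groups of the two sides at time s. With r = t(1 − e^{−2πs}), this gives

$$e^{irK_c}=e^{itZ}e^{irK}e^{-itZ}\,e^{irZ}.$$

For fixed r, this identity holds for every t > max(r, 0). So e^{irK} commutes with Z, and K_c = K + Z. Varying c shows that K commutes with both P₊ and Y. This proves (b), and completes the proof that K is a Markov generator.

*Step 4: the tail.* By (R), 𝒯e is normalized by every **U**(g_f). So 𝒯e ⊂ $\mathcal M_{y^2}$. Now

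$$\mathbf\Delta^{-is}\mathbf\Delta_1^{is}=e^{i(e^{2\pi s}-1)K}.$$

Tomita's theorem therefore gives $e^{irK}\mathcal M_{y^2}e^{-irK}\subset\mathcal M$ for r > −1. Since K commutes with e and P₊, Lemma 2(a) and (R) show that Ad e^{irK} maps 𝒯e into itself for all r > −1. This implies (c). ∎

We next remove the part of K that acts on the tail.

**Lemma 5.** *There is a Markov generator L such that*

* *L_ρ is affiliated with ℛ;*
* $\mathbf\Delta^{it}L\mathbf\Delta^{-it}=e^{-2\pi t}L$;
* *L commutes with Y, and Y² ≤ LP₊.*

*Proof.* Put N = 𝒯e + ℂ(1 − e). Let B_c be the minimal generator, in the sense of (T4), of Ad $e^{itK_c}$ on N. It vanishes on (1 − e)ℋ. By uniqueness:

* B_c = **U**(τ_c)B₀**U**(τ_c)\*;
* the boosts rescale B_c in the same way as K;
* B_c commutes with P₊, Y and every $K_{c'}$, and hence with every $B_{c'}$.

By Lemma 4(b), $K_{c+h}+K_{c-h}-2K_c=2h^2P_+$, which acts trivially on N. So $B_{c+h}+B_{c-h}-2B_c$ is affiliated with the centre of N. The boosts rescale this operator, and by Lemma 2(b) they also fix it. It is therefore zero.

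It follows that

$$B_{nh}=B_0+n(B_h-B_0)\ge0\qquad\text{for every }n\in\mathbb Z.$$

This forces B_h = B₀. Call the common value B, and put

$$L=K-B-\mathbf JB\mathbf J .$$

The three terms commute. By (T4), K − B ≥ 0. This operator induces on **J**N**J** the same flow as K, and the minimal generator of that flow is **J**B**J**. Applying (T4) again gives L ≥ 0.

Put $a_n=e^{t\min(B,n)}\in\mathcal M$. By dominated convergence, e^{−tL} is the strong limit of a_n**J**a_n**J**e^{−tK}. So it preserves 𝒫.

On ℋ_ρ the operator **J**B**J** vanishes. Hence L_ρ = K_ρ − B, which is affiliated with 𝒯′ = ℛ by (T4). The remaining properties of a Markov generator, and the scaling law, are immediate.

Finally, B commutes with **U**(τ_c). Therefore

$$L-2cY+c^2P_+=\mathbf U(\tau_c)L\mathbf U(\tau_c)^*\ge0\qquad(c\in\mathbb R).$$

On the joint spectrum of L, Y and P₊, this says Y² ≤ LP₊. ∎

## 7. Transferring the charge to null infinity

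For a unit vector η ∈ ℋ_ρ, let ξ_s(η) ∈ 𝒫 represent the state of ℳ defined by $e^{-isP_+}\eta$. It is a unit vector in ℋ_σ. It depends only on the state that η defines on M_s.

**Lemma 6.** *Let C be a Markov generator.*

(a) *For all s,*

$$\langle\xi_s(\eta),(1-e^{-C})\xi_s(\eta)\rangle\le2\langle\eta,(1-e^{-C})\eta\rangle .$$

(b) *Suppose also that C_ρ is affiliated with ℛ and that* $\mathbf\Delta^{it}C\mathbf\Delta^{-it}=e^{-2\pi t}C$. *Then the left side tends to 0 as s → ∞, for every η.*

*Proof.* (a) Since C commutes with P₊, we may take s = 0. Write η = w|η|, where w = ew(1 − e). Then ξ := ξ₀(η) = w**J**w**J**|η|. The vectors ξ, |η|, η and **J**η are unit vectors in the four different blocks.

Put a = ξ + |η| and b = η + **J**η. Then

$$a\pm b=(1\pm w)\,\mathbf J(1\pm w)\mathbf J\,|\eta|\in\mathcal P .$$

Since e^{−C} preserves 𝒫 and the blocks,

$$0\le\langle a+b,e^{-C}(a-b)\rangle=\langle a,e^{-C}a\rangle-\langle b,e^{-C}b\rangle .$$

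As ‖a‖ = ‖b‖, we obtain

$$\langle\xi,(1-e^{-C})\xi\rangle\le\langle a,(1-e^{-C})a\rangle\le\langle b,(1-e^{-C})b\rangle=2\langle\eta,(1-e^{-C})\eta\rangle .$$

(b) Let q_δ = 1(C_ρ ≤ δ) ∈ ℛ. The boosts permute these projections and fix the centre of ℛ, by Lemma 2(b). So the central support of q_δ is independent of δ > 0, and must equal 1.

Thus q_δ ⊗ 1 is a properly infinite projection of central support 1 in ℛ ⊗̄ B(ℓ²). It is therefore the range of an isometry Q in that algebra.

The vectors η and Qη define the same state on 𝒯. Since M_s decreases to 𝒯, the norm of the difference of their states on M_s tends to zero. Otherwise, a weak cluster point of norming elements would lie in 𝒯 and distinguish the two states. By (T2),

$$\|\xi_s(\eta)-\xi_s(Q\eta)\|\to0 .$$

Apply (a) to Qη. The upper limit of the left side for η is then at most 2δ, and δ is arbitrary. ∎

**Lemma 7.** *If (V) holds, then U_σ has a nonzero translation-invariant vector.*

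*Proof.* Since the boosts rescale P₋, there is a unit vector η ∈ ℋ_ρ with P₋-spectrum in [0, 1/10]. Write ξ_s = ξ_s(η). Apply Lemma 6(a) to P₋ and Lemma 6(b) to L. This gives

$$\|1(P_-\le1)\xi_s\|^2\ge\tfrac12\ \text{ for all }s,\qquad \|1(L>\delta)\xi_s\|\to0\ \text{ for all }\delta>0.\tag{9}$$

Suppose P₊ is injective on ℋ_σ. By (2) and the Stone–von Neumann theorem, the operators

$$q=YP_+^{-1/2},\qquad p=P_yP_+^{-1/2}$$

form a multiple of the Schrödinger pair. Lemma 5 and the spectrum condition give

$$1(L\le\delta)\le1(|q|\le\sqrt\delta),\qquad 1(P_-\le1)\le1(|p|\le2).$$

On L²(ℝ), the Hilbert–Schmidt norm gives

$$\|1(|p|\le2)\,1(|q|\le\sqrt\delta)\|^2\le4\sqrt\delta/\pi .$$

For small δ this contradicts (9).

So ℋ_σ contains a nonzero vector whose energy-momentum lies on the light ray P₊ = 0. Since d ≥ 3, rotations move the punctured ray to uncountably many disjoint sets. By separability its spectral projection is zero. The vector is therefore translation invariant. ∎

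## 8. From a vacuum in σ to finite statistics

For irreducible ρ the next lemma goes back to [DHR2].

**Lemma 8.** *If U_σ has a translation-invariant unit vector χ, then ρ contains an irreducible subrepresentation with finite statistics.*

*Proof.* The state ⟨χ, σ(·)χ⟩ is translation invariant. Since σ is localized, clustering shows that it equals ω. So R: aΩ ↦ σ(a)χ is an isometry intertwining id and σ. It is local by Haag duality. Then

$$\varphi(X)=R^*\bar\rho(X)R$$

is a left inverse of ρ, with ω(φ(X)) = ⟨χ, ρ̄(X)χ⟩.

Let Γ be a unitary transporting ρ to a double cone O₁ spacelike to O₀. The statistics operator ε = Γ\*ρ(Γ) is a local self-adjoint unitary, independent of these choices [DHR1]. Since ρ acts trivially on 𝒜(O₁),

$$X\varepsilon=\varepsilon\rho(X)\qquad\text{for }X\in\Gamma^*\mathcal A(O_1)\Gamma .\tag{10}$$

Put t = φ(ε). It is a self-adjoint element of ρ(𝔄)′.

*We claim that t ≠ 0.* Suppose t = 0. Let X be local, and put X_x = z(x)α_x(X)z(x)\*. For large spacelike x, apply (10) with Γ = z(x)\*. This gives φ(X_xε) = tX_x = 0. Hence

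$$\langle\bar\rho(X^*)\chi,\ U_\sigma(-x)\bar\rho(\varepsilon)\chi\rangle=\omega(\varphi(X_x\varepsilon))=0$$

on an open set of x. By the spectrum condition (Lemma 3), the left side vanishes for all x. Taking x = 0 and X = ε gives 1 = 0. This proves the claim.

Choose δ > 0 and a sign so that p = 1(±t ≥ δ) is nonzero. Let E ≤ p be a nonzero projection in ρ(𝔄)′. By Haag duality, (10) applies to E, so φ(Eε) = tE. The Schwarz inequality shows that the scalar φ(E) is at least ‖tE‖² ≥ δ². So p dominates at most δ⁻² mutually orthogonal nonzero projections of ρ(𝔄)′, and we may take E minimal.

By property B, E = ww\* for a local isometry w. The subobject w\*ρ(·)w is irreducible. It has the left inverse φ(w · w\*)/φ(E) and the statistics operator ε_E = w\*ρ(w\*)ερ(w)w. By (10),

$$w\varepsilon_Ew^*=\rho(w^*)\,\varepsilon\,\rho(w).$$

Its statistics parameter is therefore w\*tw/φ(E), which is nonzero. ∎

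Lemmas 7 and 8 prove Proposition 1.

## 9. Proofs of the theorems

### Proof of Theorem A

Let **y** = (x², …, x^{d−1}). Consider the special conformal flow

$$k_t(u,v,\mathbf y)=\Big(u+\frac{t|\mathbf y|^2}{1+tv},\ \frac v{1+tv},\ \frac{\mathbf y}{1+tv}\Big).$$

It is conjugate in the conformal group to a future lightlike translation, so its generator in U_ρ is positive. Its vector field is $|\mathbf y|^2\partial_u-v^2\partial_v-v\,\mathbf y\cdot\partial_{\mathbf y}$. From this one checks that k_t commutes with every g_f, and that

$$\Lambda_sk_t\Lambda_s^{-1}=k_{e^{-2\pi s}t},\qquad \tau_rk_t\tau_r^{-1}=k_t\,g_{t(r^2-2ry)} .$$

Let f = a + 2ry ≤ y², and put h_t = g_{−tf}k_t. Then h_t is the product of τ_r k_t τ_r⁻¹ with the u-translation by t(−a − r²), where −a − r² ≥ 0. So h_t has a positive generator, which the boosts rescale as in (T1). Moreover, h_{−t} maps W′ into itself for t ≥ 0.

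Take c ∈ M with cΩ ∈ Dom Δ_ρ^{1/2}, and put $b=c^{k_1}$. By conformal covariance, $b^{g_f^{-1}}=c^{h_1}$ commutes with 𝔄(W′), so it lies in M. Applying (T1) to h and to k gives

$$\Delta_\rho^{1/2}U_\rho(g_f)^*b\Omega=U_\rho(h_{-1})\Delta_\rho^{1/2}c\Omega=U_\rho(g_f)\Delta_\rho^{1/2}b\Omega .$$

Thus b ∈ 𝓔. The vectors cΩ form a core for Δ_ρ^{1/2}. Hence both the vectors bΩ = U_ρ(k₁)cΩ and the vectors Δ_ρ^{1/2}bΩ = U_ρ(k₋₁)Δ_ρ^{1/2}cΩ are total. So (V) holds.

Condition (V) passes to subrepresentations. Indeed, write a subrepresentation as w\*ρ(·)w, with w an isometry localized in W, and use the elements of w\*𝓔. By Proposition 1, every nonzero subrepresentation of ρ contains an irreducible one with finite statistics. A maximal orthogonal family of these exhausts ρ. ∎

### Proof of Theorem B

Let A ≠ 0 be a regular field localized in O. Translations and the boosts Λ_t preserve regularity, so we may assume Ō ⊂ V. Passing to a subrepresentation, we may also assume that ρ(𝔄)AH is total. We verify (V).

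Since A commutes with 𝔄(W′), it lies in M. Condition (3) says that

$$(A^g)^\dagger=\bar U(g)A^\dagger\qquad(g\in G,\ g\bar O\subset W).$$

By (6), and because ρ̄ is trivial on 𝔄(W), the same identity holds for An with n ∈ 𝒜(O). Choose a small neighbourhood 𝒩 of 0 such that Ō + 𝒩 ⊂ V and O₁ − 𝒩 ⊂ O for some double cone O₁. Then (An)ˣ ∈ 𝓔 for all x ∈ 𝒩.

By the Reeh–Schlieder property, the vectors (An)ˣΩ have the same closed span as the spaces U_ρ(x)AH with x ∈ 𝒩. This span is translation invariant by the spectrum condition. It is also invariant under ρ(a) for a spacelike to O + 𝒩. Every local observable has such a translate, so the span is invariant under ρ(𝔄). It is therefore all of H.

Now let 𝒦 be the closed span of the vectors

$$((An)^x)^\dagger=\bar U(x)\,n^*A^\dagger\qquad(x\in\mathcal N,\ n\in\mathcal A(O)).$$

It is invariant under all translations Ū(x), again by the spectrum condition. It is also invariant under 𝒜(O₁) = ρ̄(𝒜(O₁)). By additivity and local normality it is invariant under ρ̄(𝔄).

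So the projection onto J𝒦 lies in ρ(𝔄)′, and it commutes with Δ_ρ by admissibility. The space J𝒦 contains the vectors Δ_ρ^{1/2}(An)ˣΩ. It therefore contains the vectors (An)ˣΩ, and equals H.

This proves (V), and Proposition 1 gives the first assertion.

For the second, let p ≠ 0 be a projection in ρ(𝔄)′. There is a regular field A with pA ≠ 0, and pA is a regular field for the corresponding subrepresentation. Conclude by maximality, as before. ∎

### Proof of Corollary C

We first check that π is a DHR representation. The vector Ω is cyclic for ℱ(O), hence separating for π(𝔄(O′))″. So restriction to H is an isomorphism of this algebra onto 𝒜(O)′. By property B, both algebras have properly infinite commutants. They act on separable spaces, so the isomorphism is spatial. Thus π is a DHR representation, and it is admissible by hypothesis.

For X ∈ ℱ(O), the restriction of X to H is a field for π localized in O. If gŌ ⊂ W, then

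$$\Delta_F^{1/2}U_F(g)X\Omega=J_FU_F(g)X^*\Omega=U_F(jgj)\,J_FX^*\Omega .$$

So this field is regular. The vectors XΩ are dense in H_F, and Theorem B applies. ∎

### Proof of Theorem D

Lemmas 2, 3, 6 and 8 do not use (V). By Lemma 2(a), Lemma 6(b) applies to C = P₊. Choose η with P₋-spectrum in [0, δ], and apply Lemma 6(a) to C = P₋.

Taking δ small and then s large, we obtain unit vectors in ℋ_σ that lie arbitrarily close to the spectral subspace {P₊ + P₋ < m}. The operator P₊ + P₋ is the energy. So the gap hypothesis forces U_σ to have a nonzero translation-invariant vector, and Lemma 8 applies. ∎
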